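\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\geuc}{g_{\mathrm{euc}}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CK}{\mathcal{K}}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Failure of strong unique continuation in dimension three]{Failure of
strong unique continuation on three-dimensional spaces with non-negative Ricci
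curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a non-collapsed limit of three-dimensional manifolds with
non-negative Ricci curvature on which a non-zero harmonic function vanishes to
infinite order at a point. Strong unique continuation therefore fails on
$\RCD(0,N)$ spaces for every $N\ge3$. The limit is a continuous Riemannian metric
on $\R^3$, as close as we wish to the Euclidean one, so that all of its tangent
cones are Euclidean. No such example exists in dimension two. We obtain the same
conclusion for a Laplace eigenfunction on a compact space, and show that on
smooth three-manifolds vanishing orders are not controlled by the eigenvalue, the
diameter, the volume and a lower Ricci bound.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Strong unique continuation under a lower Ricci bound}

Let $(M,g)$ be a connected Riemannian manifold. If $g$ is Lipschitz, a non-zero
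harmonic function on $M$ vanishes to finite order at every point
\cite{AKS,GL}, a property known as \emph{strong unique continuation}. Much of the
theory of harmonic functions requires only a lower bound on the Ricci curvature,
and extends to limits of manifolds satisfying such a bound and to their synthetic
counterparts, the $\RCD(K,N)$ spaces. Whether unique continuation extends as well
is a long-standing problem, for which we refer to \cite{DZ1}.

Deng and Zhao \cite{DZ1,DZ2} proved that harmonic functions on $\RCD(K,2)$ spaces
are determined by their restriction to an open set, and that strong unique
continuation can fail on $\RCD(K,N)$ spaces when $N\ge4$. Their counterexample is
a weighted metric horn, and the function vanishes at the tip, where the tangent
cone is a half-line. In this article we show that strong unique continuation
already fails for $N=3$, and that neither collapsing nor a singular tangent cone
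is needed.

We use the following terminology.

\begin{definition}
A continuous function $u$ on a metric space \emph{vanishes to infinite order} at
a point $p$ if for every $j\in\mathbb N$,
\begin{equation}\label{eq:flat}\tag{Flat}
 \lim_{r\to0}\ r^{-j}\sup_{B_p(r)}|u|=0.
\end{equation}
\end{definition}

\begin{definition}
A \emph{non-collapsed limit with $\Ric\ge0$} of dimension $n$ is a pointed
Gromov--Hausdorff limit of smooth complete $n$-manifolds $(M_i,g_i,p_i)$ with
$\Ric\ge0$ and $\inf_i\operatorname{vol}B_{p_i}(1)>0$. A point of the limit is
\emph{regular} if every tangent cone at that point is $\R^n$.
\end{definition}

Equipped with the $n$-dimensional Hausdorff measure, such a limit is an
$\RCD(0,n)$ space, see \cite{CC,DG}. The results of Deng and Zhao leave two
questions open.
\begin{enumerate}[1.]
\item Does strong unique continuation hold on $\RCD(K,3)$ spaces?
\item Does it hold on non-collapsed spaces, at least at regular points?
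\end{enumerate}
One example answers both in the negative. Below, $\sec$ and $\scal$ are the
sectional and scalar curvatures. For a continuous metric, harmonic functions and
eigenfunctions are weak solutions in $\mathrm W^{1,2}_{\rm loc}$.

\begin{theorem}\label{thm:main}
For every $\eta>0$, there are a continuous Riemannian metric $g$ on $\R^3$,
smooth away from the origin, and a continuous function $u\not\equiv0$ with the
following properties.
\begin{enumerate}[(a)]
\item $(1+\eta)^{-1}\geuc\le g\le(1+\eta)\geuc$.
\item Away from the origin, $\Ric\ge0$ and $\sec\ge-\eta\scal$. Moreover,
$(\R^3,g)$ is a non-collapsed limit with $\Ric\ge0$.
\item The function $u$ is $g$-harmonic on all of $\R^3$ and satisfies
\eqref{eq:flat} at the origin.
\end{enumerate}
\end{theorem}

Since $g$ is continuous, every point is regular. The space is $\RCD(K,N)$ for all
$K\le0$ and $N\ge3$, and its product with $\R^{n-3}$ is a non-collapsed example
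in any dimension $n\ge3$. There is also a compact version.

\begin{theorem}\label{thm:compact}
There is a continuous Riemannian metric on $\Sp^3$, smooth away from a point $p$,
which is a non-collapsed limit with $\Ric\ge0$ and has a Laplace eigenfunction
satisfying \eqref{eq:flat} at $p$.
\end{theorem}

\subsection{Applications to vanishing orders on smooth manifolds}

On a fixed smooth manifold, the vanishing order of a harmonic function is bounded
in terms of its doubling constant at unit scale \cite{GL}. On a fixed closed
manifold, the vanishing order of an eigenfunction with eigenvalue $E$ is at most
$C\sqrt E$ \cite{DF}. Stopping our construction after finitely many steps shows
that neither bound is uniform under a lower Ricci bound, even without collapsing.

\begin{theorem}\label{thm:smooth}
For every $\eta>0$ there are $l_0,D,\Lambda>0$ such that, for every integer
$N>l_0$, the following exist.
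\begin{enumerate}[(a)]
\item A smooth metric $g$ on $\R^3$ with $\Ric\ge0$ and
$(1+\eta)^{-1}\geuc\le g\le(1+\eta)\geuc$, and a $g$-harmonic function $u$ with a
zero of order exactly $N$ at the origin, such that
\[
 \sup_{|x|\le2r}|u|\le D\sup_{|x|\le r}|u|\qquad\text{for all }r\ge1.
\]
\item A smooth metric on $\Sp^3$ with $\Ric\ge0$, diameter at most $20$ and
volume at least $1$, and an eigenfunction with eigenvalue at most $\Lambda$ which
has a zero of order exactly $N$.
\end{enumerate}
\end{theorem}

\subsection{Further remarks and earlier results}

The dimension in Theorems \ref{thm:main} and \ref{thm:compact} is optimal, since
in the plane strong unique continuation holds for uniformly elliptic equations in
divergence form with bounded measurable coefficients \cite{Al}. Our method does
not decide the case of $\RCD(K,N)$ spaces with $2<N<3$, nor that of
three-dimensional Alexandrov spaces, and it gives no explicit rate in
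\eqref{eq:flat}.

Two ideas in the proof have a long history. The first goes back to Pli\'s
\cite{Pl} and Miller \cite{Mi}: a solution is handed over from one mode to a
faster decaying one, and the resulting errors are absorbed into the leading
coefficients of the equation. The second is that the link of a cone can be
deformed slowly, with fixed volume form, while keeping $\Ric\ge0$. This is the
construction of Colding and Naber \cite{CN}, which extends examples of Perelman
\cite{Pe} and Cheeger--Colding \cite{CC}. Our task is to make the corrections
required by the first idea small enough to be compatible with the second.

Related phenomena were recently found at infinity, on smooth manifolds with
$\Ric\ge0$ and Euclidean volume growth. In \cite{OA}, the Euclidean bound on the
dimension of the space of harmonic functions of given polynomial growth is shown
to fail. Kalaj and Mitrovi\'c \cite{KM} construct, in dimension five, a harmonic
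function with polynomial growth and unbounded frequency. We do not use these
results.

\subsection{Outline of the proof}

Write $t=-\log|x|$. Up to small corrections, the metric and the function have the
form
\begin{equation}\label{eq:ansatz}
 g=e^{-2t}\big(\dd t^2+c(t)^2h_t\big),\qquad u=a(t)f_t,
\end{equation}
where $c$ increases to $1$, the $h_t$ are metrics on $\Sp^2$, and $f_t$ is an
eigenfunction of $h_t$. The decay rate of $a$ is governed by the eigenvalue of
$f_t$, which we drive to infinity. To do so, we find a loop of metrics within
distance $O(1/l)$ of the round one, along which a spherical harmonic of degree
$l$ is deformed, through eigenfunctions, into one of degree $l+1$. We run through
this loop at a small speed $\eps$, while $c$ increases at a rate proportional to
$\eps$. Three difficulties arise:
\begin{enumerate}[(i)]
\item\label{it:size} the function \eqref{eq:ansatz} is harmonic only up to an
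error of order $\eps$, whereas a general change of the metric has to be $o(\eps)$
in order to preserve $\Ric\ge0$;
\item\label{it:crit} an error cannot be absorbed into the metric near critical
points of $u$, and these appear when the nodal set of $f_t$ changes topology;
\item\label{it:local} the corrections must be compactly supported in $t$, so that
infinitely many loops can be concatenated.
\end{enumerate}
For \eqref{it:size}, we remove the leading error by an area-preserving change of
$h_t$, which affects the radial Ricci curvature only at order $\eps^2$. This is
possible even where the eigenvalue is multiple. For \eqref{it:crit} and
\eqref{it:local}, we solve an auxiliary equation with a large potential, which
moves the remaining error away from the critical points. It is then absorbed by an
explicit formula.

Section \ref{sec:geom} contains the curvature computations and the loops of
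metrics. In Section \ref{sec:elliptic}, we turn a slowly moving eigenfunction into
an exact solution. The three theorems are proved in Section \ref{sec:proofs}.

\section{Geometric preliminaries}\label{sec:geom}

\subsection{Almost conical metrics and notation}

Let $h_\circ$ be the unit round metric on $\Sp^2$ and $\omega$ its area form. A
smooth metric $h$ on $\Sp^2$ is \emph{admissible} if its area form is $\omega$.
Integrals and divergences of vector fields on $\Sp^2$ are taken with respect to
$\omega$, so that $\Delta_hf=\dv(\nabla^hf)$ for admissible $h$. The Gauss
curvature of $h$ is denoted by $K_h$.

We identify $\R^3\setminus\{0\}$ with $\R_t\times\Sp^2$ through $r=|x|=e^{-t}$,
and write a dot for $\partial_t$. On this cylinder, norms, determinants and
divergences refer to $\dd t^2+h_\circ$ unless stated otherwise. For a tensor on
$I\times\Sp^2$ depending on a small parameter $\eps$, the notation $O(\eps^j)$
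means that \emph{the tensor and each of its derivatives} are bounded by a constant
times $\eps^j$. The constant may depend on the order of the derivative, but not
on $\eps$ or on the interval $I$.

\begin{definition}
A \emph{slope function} is a smooth non-decreasing function
$b:\R\to[\frac12,1]$. We associate with it
\[
 c(t)=\int_0^\infty b(t+\tau)e^{-\tau}\,\dd\tau,\qquad \phi(r)=r\,c(-\log r).
\]
\end{definition}

We have $b\le c\le1$ and $\dot c=c-b$. Hence $\phi'(r)=b(-\log r)$, and $\phi$ is
concave.

Let $A$ be a positive definite symmetric contravariant $2$-tensor on the cylinder
with $\det A=c^2$, and put $g_A=e^{-2t}c^2A^{-1}$. This metric has volume density
$e^{-3t}c^2$, so that
\begin{equation}\label{eq:laplacian}
 e^{-3t}c^2\Delta_{g_A}u=\dv(e^{-t}A\,\dd u).
\end{equation}
If $A=c^2\partial_t\otimes\partial_t+h_t^{-1}$ with $h_t$ admissible, then $g_A$
is the metric in \eqref{eq:ansatz}, which can also be written
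$\dd r^2+\phi(r)^2h_t$.

\subsection{Curvature bounds}

The following computation is the one underlying \cite{CN}.

\begin{lemma}\label{lem:ricci}
Let $h=h_t$ be a smooth family of admissible metrics. The Ricci tensor of
$e^{-2t}(\dd t^2+c^2h)$ is given by
\begin{align*}
 \Ric(\partial_t,\partial_t)&=2\dot b/c-\tfrac14|\dot h|_h^2,\\
 \Ric(\partial_t,X)&=\tfrac12(\dv_h\dot h)(X)\qquad\text{for }X\in T\Sp^2,\\
 \Ric|_{T\Sp^2}&=(K_h-b^2+c\dot b)h+\big(bc-\tfrac12c^2\big)\dot h
 -\tfrac12c^2\big(\ddot h-\dot hh^{-1}\dot h\big).
\end{align*}
\end{lemma}

\begin{proof}
Write a prime for $\partial_r$. The spheres $r=\mathrm{const}$ have shape operator
$S=(\phi'/\phi)\,\mathrm{Id}+\frac12h^{-1}h'$, and $\tr(h^{-1}h')=0$ because the
area form of $h$ is fixed. By the Riccati, Codazzi and Gauss equations, the radial,
mixed and tangential parts of the Ricci endomorphism are
\[
 -\tr S'-\tr S^2,\qquad \dv_hS-\dd_{\Sp^2}\tr S,\qquad
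 \phi^{-2}K_h\,\mathrm{Id}-S'-(\tr S)S.
\]
It remains to substitute $\partial_t=-r\partial_r$, $\phi=rc$, $\phi'=b$ and
$r\phi''=-\dot b$.
\end{proof}

\begin{proposition}\label{prop:positive}
Let $\delta,\kappa_0>0$. Suppose that on some interval $\dot b=\delta\eps$, and
that the admissible metrics $h_t$ satisfy $h,h^{-1}=O(1)$, $\dot h=O(\eps)$ and
$K_h-b^2\ge\kappa_0$. If
\[
 g=e^{-2t}\widehat g,\qquad \widehat g=\dd t^2+c^2h_t+O(\eps^2),
\]
then for $\eps$ small enough $g$ satisfies $\Ric>0$ and $\sec\ge-C\eps\scal$, with
$C$ independent of $\eps$.
\end{proposition}

\begin{proof}
The Ricci tensor of $e^{-2t}\widehat g$ is a smooth function of the $2$-jet of
$\widehat g$, with no explicit dependence on $t$. The term $O(\eps^2)$ therefore
changes it by $O(\eps^2)$, and Lemma \ref{lem:ricci} gives
\[
 \Ric(\partial_t,\partial_t)=2\delta\eps/c+O(\eps^2),\quad
 \Ric(\partial_t,\cdot)|_{T\Sp^2}=O(\eps),\quad
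 \Ric|_{T\Sp^2}=(K_h-b^2)h+O(\eps).
\]
For small $\eps$, the value of $\Ric$ on $\tau\partial_t+X$ is thus at least
$\delta\eps\tau^2-C\eps|\tau||X|_h+\frac12\kappa_0|X|_h^2$, which is positive
definite.

With respect to $\widehat g$, one eigenvalue of $\Ric$ is at most $C\eps$, and the
other two are within $C\eps$ of $(K_h-b^2)/c^2\ge\kappa_0$. In dimension three,
the plane orthogonal to a unit vector $\nu$ has curvature
$\frac12\scal-\Ric(\nu,\nu)$. Hence $\sec\ge-C\eps e^{2t}$, while
$\scal\ge\kappa_0e^{2t}$.
\end{proof}

We also recall that the curvature operator of $\dd r^2+\phi^2h_\circ$ has
eigenvalues $-\phi''/\phi$ and $(1-\phi'^2)/\phi^2$. This metric thus has
$\sec\ge0$ whenever $\phi$ is concave and $|\phi'|\le1$.

\subsection{Paths of eigenfunctions}

A \emph{singular zero} of a function $f$ is a point where both $f$ and $\dd f$
vanish. An eigenfunction on a smooth closed surface has finitely many singular
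zeros \cite{Ch}.

\begin{definition}\label{def:path}
An \emph{eigenpath} is a smooth family $(h_s,f_s,\lambda_s)_{s\in\R}$, where $h_s$
is admissible, $\lambda_s>0$, $\|f_s\|_{\mathrm L^2}=1$ and
$\Delta_{h_s}f_s=-\lambda_sf_s$. We require that, for some $0<s_-<s_+<1$, the
family be constant on $(-\infty,s_-]$ and on $[s_+,\infty)$, and that $f_0$ and
$f_1$ have no singular zeros.
\end{definition}

Let $x\in[-1,1]$ be the height and $\vartheta$ the longitude on $\Sp^2$, and let
$Y_l$ be the positive multiple of the Legendre polynomial $P_l(x)$ with
$\|Y_l\|_{\mathrm L^2}=1$. The roots of $P_l$ are simple and lie in $(-1,1)$, so
$Y_l$ has no singular zeros.

\begin{proposition}\label{prop:path}
For every $l\ge5$, there is an eigenpath from $(h_\circ,Y_l,l(l+1))$ to
$(h_\circ,Y_{l+1},(l+1)(l+2))$ along which
\[
 \lambda_s\ge l(l+1),\qquad K_{h_s}\ge1-\frac{16}{l+1},\qquad
 \Big(1+\frac4l\Big)^{-1}h_\circ\le h_s\le\Big(1+\frac4l\Big)h_\circ.
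\]
\end{proposition}

\begin{proof}
Put $m=l+1$ and $\varrho=1-x^2$. For $0\le\kappa\le4/m$, let
$p=\varrho+\kappa\varrho^2$ and
\[
 h^\kappa=\frac{\dd x^2}{p}+p\,\dd\vartheta^2
 =h_\circ-\frac{\kappa\,\dd x^2}{1+\kappa\varrho}+\kappa(\varrho\,\dd\vartheta)^2.
\]
The form $\varrho\,\dd\vartheta$ is smooth on $\Sp^2$, so $h^\kappa$ is a smooth
metric. It is admissible, it lies between $(1+\kappa)^{-1}h_\circ$ and
$(1+\kappa)h_\circ$, and its curvature is $-p''/2=1+\kappa(2-6x^2)\ge1-4\kappa$.

For $j\ge0$, the Laplacian preserves the space of functions $w(x)\cos j\vartheta$,
on which its Rayleigh quotient is
\begin{equation}\label{eq:rayleigh}
 \int_{-1}^1\Big(p\,w'^2+\frac{j^2w^2}{p}\Big)\dd x\Big/\int_{-1}^1w^2\,\dd x.
\end{equation}
Its eigenvalues on this space are simple, because the Wronskian
$p(w_1w_2'-w_2w_1')$ of two eigenfunctions with the same eigenvalue is constant
and tends to zero at the poles. By perturbation theory \cite[Chapter VII]{Ka},
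they depend smoothly on $\kappa$, and so do suitably signed normalised
eigenfunctions.

Let $(\zeta(\kappa),Z_\kappa)$ be the eigenpair with $j=0$ issued from
$(l(l+1),Y_l)$. Since $p$ increases with $\kappa$, the min-max principle gives
$\zeta(\kappa)\ge l(l+1)$. Let $(\sigma(\kappa),S_\kappa)$ be the lowest eigenpair
with $j=m$. At $\kappa=0$ it corresponds to $w=\varrho^{m/2}$, and
$\sigma(0)=m(m+1)>\zeta(0)$. We test \eqref{eq:rayleigh} with this $w$. Using
\[
 \frac1p=\frac1\varrho-\frac{\kappa}{1+\kappa\varrho}
 \le\frac1\varrho-\frac\kappa{1+\kappa},\qquad
 \int_{-1}^1x^2\varrho^m\,\dd x=\frac1{2m+3}\int_{-1}^1\varrho^m\,\dd x,
\]
we obtain
\[
 \sigma(\kappa)\le m(m+1)-\kappa m^2\Big(\frac1{1+\kappa}-\frac1{2m+3}\Big).
\]
For $\kappa=4/m$ and $m\ge6$ the bracket exceeds $\frac12$, so
$\sigma(4/m)\le m(m-1)\le\zeta(4/m)$. There is therefore a smallest
$\kappa_*\in(0,4/m]$ with $\sigma(\kappa_*)=\zeta(\kappa_*)$, and
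$\sigma\ge\zeta\ge l(l+1)$ on $[0,\kappa_*]$.

The eigenpath consists of four pieces. First, follow $(h^\kappa,Z_\kappa)$ from
$\kappa=0$ to $\kappa_*$. Second, with the metric fixed, rotate $Z_{\kappa_*}$
into the orthogonal function $S_{\kappa_*}$ inside their common eigenspace. Third,
follow $(h^\kappa,S_\kappa)$ back to $\kappa=0$. Fourth, rotate $S_0$ into
$Y_{l+1}$ among the spherical harmonics of degree $l+1$. We parametrise each piece
so that it is constant near its endpoints.
\end{proof}

\section{Elliptic tools}\label{sec:elliptic}

Throughout this section we fix an eigenpath, write $\Delta_s$ and $\nabla^s$ for
the Laplacian and gradient of $h_s$, and set
\[
 G=\{(s,\theta)\in[0,1]\times\Sp^2:\ \theta\text{ is not a singular zero of }f_s\}.
\]
This set is open in $[0,1]\times\Sp^2$. Each slice $G_s$ is the complement of a
finite set, and $G_s=\Sp^2$ for $s\notin(s_-,s_+)$.

We begin with three lemmas on the sphere. The first one will remove the error of
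order $\eps$. It is a transversality statement in the spirit of Uhlenbeck
\cite{Uh}.

\begin{lemma}\label{lem:corrector}
There are functions $w_s$ of mean zero, and fields $k_s$ of trace-free
$h_s$-symmetric endomorphisms of $T\Sp^2$, smooth in all variables and vanishing
for $s\notin(s_-,s_+)$, such that
\begin{equation}\label{eq:corrector}
 (\Delta_s+\lambda_s)w_s+\dv(k_s\nabla^sf_s)=\partial_sf_s.
\end{equation}
\end{lemma}

\begin{proof}
For a trace-free symmetric $k$, put $T_sk=\dv(k\nabla^sf_s)$. The formal adjoint
$T_s^*\psi$ is minus the trace-free part of the symmetric product of $\dd f_s$ and
$\dd\psi$. In dimension two this gives, with norms taken for $h_s$,
\[
 |T_s^*\psi|^2=\tfrac12|\dd f_s|^2|\dd\psi|^2.
\]
The operator $P_s=(\Delta_s+\lambda_s)^2+T_sT_s^*$ is self-adjoint and elliptic of
order four. If $P_s\psi=0$, then $(\Delta_s+\lambda_s)\psi=0$ and
$|\dd f_s||\dd\psi|=0$. The set where $\dd f_s\ne0$ is dense: on an open set where
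$\dd f_s=0$ the eigenvalue equation forces $f_s=0$, which would give infinitely
many singular zeros. Hence $\psi$ is constant, and $\psi=0$ as $\lambda_s>0$.

Thus $P_s:\mathrm H^{j+4}\to\mathrm H^j$ is a smooth family of isomorphisms for
every $j$, and $\psi_s=P_s^{-1}\partial_sf_s$ is smooth in all variables. We take
$w_s=(\Delta_s+\lambda_s)\psi_s$ and $k_s=T_s^*\psi_s$. Since $\int f_s=0$ for all
$s$, integrating \eqref{eq:corrector} gives $\int w_s=0$.
\end{proof}

\begin{lemma}\label{lem:potential}
There are smooth functions $W\ge0$ and $\Psi>0$ on $[0,1]\times\Sp^2$ such that
$\supp W\subset G$ and, for every $s\in[0,1]$,
\[
 (\Delta_s+\lambda_s-W_s)\Psi_s\le-2\Psi_s\qquad\text{and}\qquad\int W_s>0.
\]
\end{lemma}

\begin{proof}
Take smooth functions $W^j\ge0$, supported in $G$, which tend to infinity locally
uniformly on $G$. We claim that the lowest eigenvalue of $-\Delta_s+W^j_s$ tends
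to infinity uniformly in $s$. Otherwise, along a subsequence, there are $s_j\to s$
and $\mathrm L^2$-normalised functions $\psi_j$, bounded in $\mathrm H^1$, with
$\int W^j_{s_j}\psi_j^2$ bounded. By Rellich's theorem, a further subsequence
converges in $\mathrm L^2$. The limit has norm one and vanishes on $G_s$, which is
impossible because $G_s$ has full measure.

Let $W=W^j$, with $j$ so large that this eigenvalue is at least $\lambda_s+2$ for
all $s$. In particular, $W_s\not\equiv0$. Let $\Psi_s$ be the positive normalised
ground state. It is smooth in $s$ because the lowest eigenvalue is simple.
\end{proof}

\begin{lemma}\label{lem:divergence}
For every compact set $\CK\subset G$, there is a compact set $\CK'\subset G$ with
the following property. Let $s=\eps(t-T)$, and let $F=O(\eps^2)$ be a function on
$[T,T+1/\eps]\times\Sp^2$ which is supported in $\{(s,\theta)\in\CK\}$ and has
mean zero for every $t$. Then $F=\dv Z$ for a vector field $Z=O(\eps^2)$, tangent
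to $\Sp^2$ and supported in $\{(s,\theta)\in\CK'\}$, which vanishes on every slice
on which $F$ vanishes.
\end{lemma}

\begin{proof}
Given $s_0\in[0,1]$, let $U$ be the complement in $\Sp^2$ of small disjoint closed
discs centred at the singular zeros of $f_{s_0}$ and not meeting $\CK_{s_0}$. Let
$U'\subset U$ be a compact neighbourhood of $\CK_{s_0}$. For $s$ near $s_0$, we
have $\CK_s\subset U'$ and $\overline U\subset G_s$.

Since $U$ is connected, the Poincar\'e lemma with compact supports provides a
linear right inverse $R$ of the divergence, from functions of mean zero supported
in $U'$ to vector fields supported in $U$, which is bounded in every
$\mathrm C^j$ norm. Indeed, as in \cite{Mo}, one splits the function into pieces
of mean zero supported in finitely many coordinate squares, and integrates each
piece one variable at a time.

Cover $[0,1]$ by finitely many such neighbourhoods of points $s_0$, with operators
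$R_i$ and a subordinate partition of unity $\chi_i$. The field
$Z(t,\cdot)=\sum_iR_i\big(\chi_i(s)F(t,\cdot)\big)$ has the required properties.
\end{proof}

We now turn to the radial variable. Given a slope function, a smooth function
$\lambda(t)$ and a number $E\ge0$, consider the equation
\begin{equation}\label{eq:radial}
 \partial_t(e^{-t}c^2\dot a)=e^{-t}\mu a,\qquad \mu=\lambda-Ee^{-2t}c^2.
\end{equation}
In the variable $r$, it reads $(\phi^2a')'=(\lambda-E\phi^2)a$. On an interval
where $h_t=h$ and $\lambda$ are constant and $\Delta_hf=-\lambda f$, it says that
$u=af$ solves $(\Delta_g+E)u=0$ for the metric in \eqref{eq:ansatz}.

\begin{lemma}\label{lem:radial}
Suppose that $\mu\ge1$ on $[T,\infty)$, and let $a>0$ solve \eqref{eq:radial} with
$\int_T^\infty e^{-t}\dot a^2\,\dd t<\infty$. Then, for $t\ge T$, the function
$y=-c^2\dot a/a$ is positive and satisfies
\begin{equation}\label{eq:riccati}
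 \dot y=y^2/c^2+y-\mu,
\end{equation}
as well as
\begin{equation}\label{eq:ybounds}
 4y(t)^2+y(t)\ge\inf_{[t,\infty)}\mu,\qquad
 y(t)\le2+\Big(2\sup_{[t,t+1]}\mu\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $e^{-t}c^2\dot a$ is strictly increasing. If it were non-negative
somewhere, it would later be bounded below by a positive constant, and the
integral would diverge. Hence $y>0$, and \eqref{eq:riccati} is a restatement of
\eqref{eq:radial}.

Recall that $1\le c^{-2}\le4$. If the first inequality in \eqref{eq:ybounds}
failed at $t$, then from $t$ onwards $y$ would decrease at a rate bounded away
from zero until it vanished. If the second one failed, we would have $y(t)>2$ and
$\dot y\ge y^2/2$ on $[t,t+1]$, so that $y$ would blow up in this interval.
\end{proof}

The next proposition is the main step of the construction.

\begin{proposition}\label{prop:exact}
Let $I=[T,T+1/\eps]$ and $s=\eps(t-T)$. Let $a>0$ solve \eqref{eq:radial} on $I$
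with $\lambda(t)=\lambda_s$, and put $\alpha=-\dot a/a$. Assume that, on $I$,
\begin{equation}\label{eq:slow}
 C_0^{-1}\le\alpha\le C_0,\qquad\dot\alpha=O(\eps),\qquad\dot c=O(\eps).
\end{equation}
If $\eps$ is small enough, there are admissible metrics
$\widetilde h_t=h_s+O(\eps)$, a function $V=f_s+O(\eps)$ and a smooth metric
\[
 g=e^{-2t}\big(\dd t^2+c^2\widetilde h_t+O(\eps^2)\big)
\]
such that $(\Delta_g+E)(aV)=0$ on $I\times\Sp^2$. Near both ends of $I$, we have
$V=f_s$ and $g=e^{-2t}(\dd t^2+c^2h_s)$. The threshold for $\eps$ and all implied
constants depend only on the eigenpath and on the constants in \eqref{eq:slow}.
\end{proposition}

\begin{proof}
Put $q=c^2(2\alpha+1)-2c\dot c$, so that $q=O(1)$ and $\dot q=O(\eps)$. With $w_s$
and $k_s$ from Lemma \ref{lem:corrector}, define
\[
 \widetilde h_t^{-1}=\exp(\eps qk_s)\,h_s^{-1},\qquad v=f_s+\eps qw_s,\qquad
 A=c^2\partial_t\otimes\partial_t+\widetilde h_t^{-1}.
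\]
The metrics $\widetilde h_t$ are admissible, because $k_s$ is symmetric and
trace-free. For any function $V$, equation \eqref{eq:radial} gives
\begin{equation}\label{eq:conjugated}
 \dv\big(e^{-t}A\,\dd(aV)\big)+Ee^{-3t}c^2aV=e^{-t}a\,LV,\qquad
 L=c^2\partial_t^2-q\partial_t+\Delta_{\widetilde h_t}+\lambda_s.
\end{equation}
Note that if $V$ has mean zero on every slice, then so does $LV$.

\emph{Step 1: the error is of second order.} We have
$\dot v=\eps\partial_sf_s+O(\eps^2)$ and $\ddot v=O(\eps^2)$. By
\eqref{eq:corrector},
\[
 (\Delta_{\widetilde h_t}+\lambda_s)v
 =\eps q\big((\Delta_s+\lambda_s)w_s+\dv(k_s\nabla^sf_s)\big)+O(\eps^2)
 =\eps q\,\partial_sf_s+O(\eps^2).
\]
Therefore $Lv=O(\eps^2)$. Moreover, $Lv=0$ for $s\notin(s_-,s_+)$, and $v$ has
mean zero on every slice.

\emph{Step 2: moving the error into $G$.} Let $W$ and $\Psi$ be given by Lemma
\ref{lem:potential}. For small $\eps$,
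\[
 (L-W)\Psi=(\Delta_s+\lambda_s-W)\Psi+O(\eps)\le-\Psi.
\]
The elliptic operator $z\mapsto\Psi^{-1}(L-W)(\Psi z)$ thus has zeroth order
coefficient at most $-1$. By the maximum principle and Schauder theory
\cite[Chapters 3 and 6]{GT}, the problem
\[
 (L-W)z=Lv\ \text{ in }I\times\Sp^2,\qquad z=0\ \text{ on }\partial I\times\Sp^2
\]
has a smooth solution, and $|z|/\Psi\le\sup(|Lv|/\Psi)\le C\eps^2$. The operator
$L-W$ is uniformly elliptic with coefficients that are $O(1)$. Interior estimates
on balls of unit size then give $z=O(\eps^2)$ at distance at least $1$ from
$\partial I\times\Sp^2$.

Fix $\chi\in\mathrm C_c^\infty((0,1))$ equal to $1$ on $[s_-,s_+]$, and let
$\beta_s=W_s/\int W_s$. Put
\[
 m(t)=\chi(s)\int z(t,\cdot),\qquad V=v-\chi z+m\beta.
\]
For small $\eps$, the support of $\chi(s)$ is at distance at least $1$ from
$\partial I$, so $V=v+O(\eps^2)$. The function $V$ has mean zero on every slice.
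Since $\chi Lv=Lv$, we find
\[
 F:=LV=-\chi Wz-[L,\chi]z+L(m\beta).
\]
Hence $F=O(\eps^2)$ has mean zero on every slice, vanishes for
$s\notin\supp\chi$, and is supported where $(s,\theta)$ lies in
\[
 \CK=\supp W\cup(\supp\chi'\times\Sp^2).
\]
This is a compact subset of $G$ which does not depend on $\eps$. Let $Z$ be the
vector field given by Lemma \ref{lem:divergence}.

\emph{Step 3: absorbing the error.} Write $\dd(aV)=a\xi$, so that
\[
 \xi=-\alpha f_s\,\dd t+\dd_{\Sp^2}f_s+O(\eps).
\]
Since $\CK'$ is a compact subset of $G$ and $\alpha\ge C_0^{-1}$, the norm $|\xi|$
is bounded below on $\supp Z$, uniformly for small $\eps$. Identifying vectors and
covectors by means of $\dd t^2+h_\circ$, set
\[
 A_1=A-\frac{Z\otimes\xi+\xi\otimes Z}{|\xi|^2}
 +\frac{\langle Z,\xi\rangle\,\xi\otimes\xi}{|\xi|^4}.
\]
Then $A_1=A+O(\eps^2)$ and $A_1\xi=A\xi-Z$. To restore the determinant, put
\[
 A_2=A_1+\Big(\frac{c}{\sqrt{\det A_1}}-1\Big)
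 \Big(A_1-\frac{A_1\xi\otimes A_1\xi}{A_1(\xi,\xi)}\Big).
\]
Outside $\supp Z$, both formulas are read as $A_1=A_2=A$, and the tensors are
smooth. Passing from $A_1$ to $A_2$ leaves $A_1\xi$ unchanged, and multiplies the
quadratic form by $c/\sqrt{\det A_1}$ on the plane $A_1$-orthogonal to $\xi$.
Consequently,
\[
 A_2=A+O(\eps^2),\qquad A_2\xi=A\xi-Z,\qquad\det A_2=c^2.
\]
As $Z$ is tangent to the spheres, \eqref{eq:conjugated} yields
\[
 \dv\big(e^{-t}A_2\,\dd(aV)\big)+Ee^{-3t}c^2aV=e^{-t}a\,(F-\dv Z)=0.
\]
By \eqref{eq:laplacian}, the metric $g=g_{A_2}$ is as required. All corrections
vanish for $s\notin\supp\chi$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

The three proofs rely on one construction, which we describe first. We may assume
that $\eta\le\frac1{10}$. Let $l_0\ge40$ be an integer, to be taken large in terms
of $\eta$, and put
\[
 \Lambda=16\pi^2+4l_0(l_0+1),\qquad\gamma_l=1-\frac{16}l,\qquad
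 \delta_l=\frac{\gamma_l-\gamma_{l-1}}4.
\]
Fix $t_{l_0}\ge1$ such that $\Lambda e^{-2t_{l_0}}\le1$. Given numbers
$\eps_l\in(0,\frac14)$ for $l\ge l_0$, define $t_{l+1}=t_l+3/\eps_l$.

On $[t_l,t_{l+1}]$ we use the variable $s=\eps_l(t-t_l)-1\in[-1,2]$, and we call
$I_l$ the middle third, where $0\le s\le1$. We define $h(t)$, $f(t)$ and
$\lambda(t)$ on $[t_l,t_{l+1}]$ as the value at $s$ of the $l$-th eigenpath of
Proposition \ref{prop:path}, and extend them as constants to $t\le t_{l_0}$. They
are smooth on $\R$. Finally, we choose a slope function $b$ which is constant on
$(-\infty,t_{l_0}]$ and satisfies
\[
 b(t_l)=\gamma_{l-1},\qquad\dot b=\delta_l\eps_l\ \text{ on }[t_l+1,t_{l+1}-1].
\]
For $E\in[0,\Lambda]$ and $t\ge t_l$, we have $\mu\ge l(l+1)-1$ in
\eqref{eq:radial}.

\begin{lemma}\label{lem:uniform}
Let $E\in[0,\Lambda]$, and let $a>0$ solve \eqref{eq:radial} with
$\int_0^\infty e^{-t}\dot a^2\,\dd t<\infty$. Then \eqref{eq:slow} holds on $I_l$
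with $\eps=\eps_l$ and with constants depending only on $l$. This remains true if,
for $t\ge t_{l+1}$, we replace $b$ by any other continuation as a slope function
and $\lambda$ by any other smooth continuation with $\lambda\ge2$.
\end{lemma}

\begin{proof}
We work on the interval $J$ where $0\le s\le\frac32$. There,
\[
 0\le\dot c(t)=\int_0^\infty\big(b(t+\tau)-b(t)\big)e^{-\tau}\,\dd\tau
 \le\delta_l\eps+e^{1-1/(2\eps)}
\]
and $\ddot c=\dot c-\delta_l\eps$, so that $\dot c=O(\eps)$. We also have
$\dot\lambda=O(\eps)$ and $Ee^{-2t}\le e^{-2/\eps}$, whence $\dot\mu=O(\eps)$. The
positive root $y_0$ of $y_0^2/c^2+y_0=\mu$ therefore satisfies $y_0=O(1)$ and
$\dot y_0=O(\eps)$.

By \eqref{eq:ybounds}, $y=c^2\alpha$ is bounded above and below on $J$ by positive
constants depending only on $l$. By \eqref{eq:riccati}, the difference $d=y-y_0$
solves
\begin{equation}\label{eq:difference}
 \dot d=\Big(1+\frac{y+y_0}{c^2}\Big)d-\dot y_0.
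\end{equation}
The coefficient of $d$ is at least $1$. Integrating backwards from the right
endpoint of $J$ gives $|d|\le Ce^{-1/(2\eps)}+C\eps$ on $I_l$. Equation
\eqref{eq:difference} and its successive derivatives then show that $d=O(\eps)$ on
$I_l$. Hence $\dot y=O(\eps)$ and $\dot\alpha=O(\eps)$.
\end{proof}

We can now fix the $\eps_l$, independently of $E$ and $a$. On $I_l$,
\[
 K_{h(t)}-b^2\ge1-\frac{16}{l+1}-\gamma_l=\frac{16}{l(l+1)}.
\]
By Lemma \ref{lem:uniform}, we may take $\eps_l$ so small that Proposition
\ref{prop:exact} applies on $I_l$, and that Proposition \ref{prop:positive}
applies to the resulting metric $g$ and gives
\begin{equation}\label{eq:curvature}
 \Ric\ge0,\qquad\sec\ge-\eta\scal.
\end{equation}
Let $M_l$ be the maximum of $|f_s|$ over $\Sp^2$ and over the $l$-th eigenpath.
Decreasing $\eps_l$, we arrange that on $I_l$ we have $|V|\le M_l+1$, that $g$ is
within a factor $1+1/l$ of $e^{-2t}(\dd t^2+c^2h(t))$, and that
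$e^{3/\eps_l}\ge M_{l+1}+1$.

Given $E$ and $a$ as in Lemma \ref{lem:uniform}, we define $g$ and $u=aV$ by
Proposition \ref{prop:exact} on each $I_l\times\Sp^2$. Elsewhere $h(t)=h_\circ$
and $f(t)$ is locally constant in $t$, and we put
\[
 g=\dd r^2+\phi^2h_\circ,\qquad u=a(t)f(t).
\]
The pair $(g,u)$ is smooth away from the origin, where it satisfies
$(\Delta_g+E)u=0$ and \eqref{eq:curvature}. For $t\ge t_l$ we have
$\gamma_{l-1}\le c\le1$, so $g$ is within a factor $1+C/l$ of $\geuc$, with $C$
absolute. For $t\le t_{l_0}$ the same holds with $l=l_0$. Thus $g$ extends
continuously to the origin, and we fix $l_0$ so that $C/l_0\le\eta$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $E=0$. Let $a$ minimise $\int_0^1(\phi^2a'^2+\lambda a^2)\,\dd r$ among
functions equal to $1$ at $r=1$. We may take $a\ge0$, and then $a>0$ because it is
a non-zero solution of the linear equation \eqref{eq:radial}. Since $a'>0$ by
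Lemma \ref{lem:radial} and $\phi^2a'$ increases, the solution extends to a positive
one for all $r>0$. The construction above gives a pair $(g,u)$ satisfying (a) and
the curvature inequalities in (b).

By \eqref{eq:ybounds}, $-\dot a/a\ge y\to\infty$ as $t\to\infty$, so
$e^{jt}a(t)\to0$ for every $j$. For $l>l_0$ and $t\in[t_l,t_{l+1}]$,
\[
 |u|\le(M_l+1)\,a(t)\le e^{t_l}a(t)\le e^ta(t).
\]
Hence $u$, extended by $u(0)=0$, is continuous and satisfies \eqref{eq:flat}.

Let $\chi_\rho$ be a cutoff vanishing for $|x|\le\rho$ and equal to $1$ for
$|x|\ge2\rho$, with $\int|\nabla\chi_\rho|^2\le C\rho$. Caccioppoli's inequality
with these cutoffs shows that the locally bounded function $u$ lies in
$\mathrm W^{1,2}_{\rm loc}(\R^3)$. Multiplying test functions by $\chi_\rho$ and
letting $\rho\to0$ shows that $u$ is a weak solution across the origin. This
proves (c).

It remains to approximate $g$ by smooth metrics. Put $r_l=e^{-t_l}$ and
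$\rho_l=r_l-\phi(r_l)$. Since $\phi'<1$, the concave function
$\min(\phi(r),r-\rho_l)$ equals $r-\rho_l$ on $[\rho_l,r_l]$ and $\phi$ on
$[r_l,\infty)$. Smooth its corner in a small neighbourhood of $r_l$, preserving
concavity, and call the result $\phi_l$. Near $r=r_l$ we have
$g=\dd r^2+\phi^2h_\circ$, so we may replace the part of $g$ inside a sphere of
radius slightly larger than $r_l$ by $\dd r^2+\phi_l^2h_\circ$, $r\ge\rho_l$. This
cap is flat near its centre and has $\sec\ge0$.

We obtain smooth complete manifolds with $\Ric\ge0$. The cap, the ball that it
replaces, and their common boundary all have diameter at most $Cr_l$. These
manifolds therefore converge to $(\R^3,g)$ in the pointed Gromov--Hausdorff sense,
and their unit balls have volume bounded below by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $R=3+\phi(3)\le6$. We replace $\phi$ by a concave smoothing of
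$\min(\phi(r),R-r)$ on $[0,R]$, which equals $\phi$ on $[0,2]$ and $R-r$ near $R$.
This closes the ball $\{r\le2\}$ into a three-sphere by a smooth cap with
$\sec\ge0$. Let
\[
 E=\inf_a\ \int_0^R(\phi^2a'^2+\lambda a^2)\,\dd r\Big/\int_0^R\phi^2a^2\,\dd r.
\]
The infimum is attained, because $\lambda/\phi^2\to\infty$ at both endpoints
prevents a minimising sequence from concentrating there. As before, the minimiser
may be taken positive, and it solves $(\phi^2a')'=(\lambda-E\phi^2)a$. On $[1,2]$
we have $\frac12\le\phi\le2$ and $\lambda=l_0(l_0+1)$. Testing with
$\sin\pi(r-1)$ on this interval gives $0<E\le\Lambda$.

We apply the construction with this $E$ and this $a$. It changes
$\dd r^2+\phi^2h_\circ$ only for $r<1$. Near $r=R$ the metric is flat, and
finiteness of the energy forces $a$ to be a multiple of the regular spherical
Bessel function of order $l_0$. Hence $u=aY_{l_0}$ is smooth there. The arguments
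in the proof of Theorem \ref{thm:main} show, without change, that $u$ solves
$(\Delta_g+E)u=0$ across $r=0$, that it satisfies \eqref{eq:flat} there, and that
the space is a non-collapsed limit with $\Ric\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
We keep only the steps $l_0\le l<N$. For $t\ge t_N$, we put $h(t)=h_\circ$,
$f(t)=Y_N$ and $\lambda(t)=N(N+1)$, and we continue $b$ as a slope function equal
to $1$ for large $t$. By the last assertion of Lemma \ref{lem:uniform}, both
preceding constructions go through with the same $\eps_l$.

The metric is now Euclidean near the origin. By finiteness of the energy, $a$ is
there a positive multiple of $r^N$ if $E=0$, and of the regular spherical Bessel
function of order $N$ if $E>0$. In both cases $u$ is smooth and has a zero of
order exactly $N$.

In the harmonic case, $u=aY_{l_0}$ for $r\ge1$, and \eqref{eq:ybounds} bounds
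$ra'/a=y/c^2$ on this region in terms of $l_0$ alone. Together with the maximum
principle, this gives the doubling inequality in (a). In the compact case,
$E\le\Lambda$. Every point is within distance $R\sqrt{1+\eta}<10$ of the origin,
and the ball $\{r\le1\}$ has volume greater than $1$. This proves (b).
\end{proof}

\begin{thebibliography}{AKS62}

\bibitem[AKS62]{AKS} N.~Aronszajn, A.~Krzywicki and J.~Szarski, \emph{A unique
continuation theorem for exterior differential forms on Riemannian manifolds},
Ark. Mat. 4 (1962), 417--453.

\bibitem[Ale12]{Al} G.~Alessandrini, \emph{Strong unique continuation for general
elliptic equations in 2D}, J. Math. Anal. Appl. 386 (2012), 669--676.

\bibitem[CC97]{CC} J.~Cheeger and T.~H.~Colding, \emph{On the structure of spaces
with Ricci curvature bounded below.~I}, J. Differential Geom. 46 (1997), 406--480.

\bibitem[Che76]{Ch} S.-Y.~Cheng, \emph{Eigenfunctions and nodal sets}, Comment.
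Math. Helv. 51 (1976), 43--55.

\bibitem[CN13]{CN} T.~H.~Colding and A.~Naber, \emph{Characterization of tangent
cones of noncollapsed limits with lower Ricci bounds and applications}, Geom.
Funct. Anal. 23 (2013), 134--148.

\bibitem[DF88]{DF} H.~Donnelly and C.~Fefferman, \emph{Nodal sets of
eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988), 161--183.

\bibitem[DPG18]{DG} G.~De~Philippis and N.~Gigli, \emph{Non-collapsed spaces with
Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018), 613--650.

\bibitem[DZ23]{DZ1} Q.~Deng and X.~Zhao, \emph{Failure of strong unique
continuation for harmonic functions on RCD spaces}, J. Reine Angew. Math. 795
(2023).

\bibitem[DZ24]{DZ2} Q.~Deng and X.~Zhao, \emph{Unique continuation problem on RCD
spaces.~I}, Geom. Dedicata 218 (2024).

\bibitem[GL86]{GL} N.~Garofalo and F.-H.~Lin, \emph{Monotonicity properties of
variational integrals, $A_p$ weights and unique continuation}, Indiana Univ.
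Math. J. 35 (1986), 245--268.

\bibitem[GT01]{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial
differential equations of second order}, Springer, 2001.

\bibitem[Kat76]{Ka} T.~Kato, \emph{Perturbation theory for linear operators},
second edition, Springer, 1976.

\bibitem[KM26]{KM} D.~Kalaj and D.~Mitrovi\'c, \emph{Polynomial growth and
unbounded harmonic frequency in dimension five}, arXiv:2612.50177.

\bibitem[Mil74]{Mi} K.~Miller, \emph{Nonunique continuation for uniformly
parabolic and elliptic equations in self-adjoint divergence form with H\"older
continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem[Mos65]{Mo} J.~Moser, \emph{On the volume elements on a manifold}, Trans.
Amer. Math. Soc. 120 (1965), 286--294.

\bibitem[Ope26]{OA} OpenAI, \emph{A counterexample to integer-degree harmonic
dimension comparison}, preprint, September 2026, github.com/openai/math.

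\bibitem[Per97]{Pe} G.~Perelman, \emph{A complete Riemannian manifold of positive
Ricci curvature with Euclidean volume growth and nonunique asymptotic cone}, in
Comparison geometry, MSRI Publ. 30, 1997, 165--166.

\bibitem[Pli63]{Pl} A.~Pli\'s, \emph{On non-uniqueness in Cauchy problem for an
elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci.
Math. Astronom. Phys. 11 (1963), 95--100.

\bibitem[Uhl76]{Uh} K.~Uhlenbeck, \emph{Generic properties of eigenfunctions},
Amer. J. Math. 98 (1976), 1059--1078.

\end{thebibliography}
\end{document}
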